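\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}\def\DD{\mathbb D}
\def\Qbar{\overline{\QQ}}\def\tr{\mathrm{trans}}
\def\diag{\operatorname{diag}}\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}

\title{Points of bounded height on holonomic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the polylogarithmic bound of Wilkie's conjecture for subsets of $\RR^n$ given by polynomial equations and inequalities in functions that satisfy linear differential equations over $\Qbar(x_1,\dots,x_n)$. The domain may be unbounded, the singularities may be irregular, and the functions may oscillate without restriction. Examples include the whole graphs of Bessel and Airy functions and the zero sets of oscillatory integrals. If $\pi$ is allowed in the differential equations, as it is for $\sin \pi x$, the points lie in polylogarithmically many progressions contained in the set.
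\end{abstract}

\maketitle

\section{Introduction}

The \textbf{height} of an algebraic number is its absolute multiplicative Weil height; for a reduced fraction $a/b$ this is $\max\{|a|,|b|\}$. Given $X\subseteq\RR^n$ and $g,T\ge1$, let $X(g,T)$ be the set of algebraic points $x\in X$ with $[\QQ(x):\QQ]\le g$ whose coordinates have height at most $T$. Let $X^\tr$ be what remains of $X$ after deleting its infinite connected semialgebraic subsets. Following Comte and Miller \cite{CM}, we say that $X$ has \textbf{finite order} if $\#X(1,T)$ is eventually bounded by a power of $\log T$.

Which transcendental sets have finite order? If $X$ is definable in an o-minimal structure, then $\#X^\tr(1,T)=O_\epsilon(T^\epsilon)$ by Pila and Wilkie \cite{PW}, and this cannot be improved even for compact analytic curves (see Surroca \cite{Su}). Wilkie conjectured that $X^\tr$ has finite order when $X$ is definable in the real exponential field. Binyamini and Novikov \cite{BN17} proved the analogue for restricted elementary functions, and Binyamini, Novikov and Zak \cite{BNZ} proved the conjecture, allowing restricted Pfaffian functions as well. For other differential equations over number fields, polylogarithmic bounds are known on compact pieces of solutions, under various further hypotheses (Binyamini \cite{Bi19}, \cite{Bi22}, Comte and Yomdin \cite{CY}). For $E$-functions there is the much stronger theory of Siegel and Shidlovskii \cite{Sh}, which depends on the arithmetic of their Taylor coefficients.

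Comte and Miller \cite{CM} showed that some curves outside the o-minimal setting have finite order, among them logarithmic spirals and oscillating solutions of Euler's equation. One factor in their bound is the number of times that the relevant part of the curve can meet an algebraic curve. This factor is small because their curves oscillate at a logarithmic rate, as solutions do at a regular singular point. At an irregular singular point it is a power of $T$: the graph of $J_0$ over $[0,T]$ meets the horizontal axis about $T/\pi$ times. The difficulty is real, since the graph of $\sin\pi x$ has infinite order.

In this paper we allow all singularities and all dimensions. Let $\Sigma\subseteq\RR^n$ be semialgebraic and let $K$ be a subfield of $\CC$. A function $\Sigma\to\CC$ is \textbf{holonomic over $K$} if it extends to an analytic function on a neighbourhood of $\Sigma$ which, for each $i$, is annihilated by a nonzero operator $\sum_j b_j(x)\,\partial^j/\partial x_i^j$ with $b_j\in K[x_1,\dots,x_n]$. Nothing is assumed about initial values, or about behaviour at infinity or at the frontier of $\Sigma$. A semialgebraic set has \textbf{complexity} at most $\delta$ if it is a boolean combination of sign conditions on real polynomials whose degrees add up to at most $\delta$.

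\begin{thm}\label{intro}
Let $f\colon\Sigma\to\RR^s$ have components that are holonomic over $\Qbar$. There is $\kappa>0$ such that, for all $\delta,g,T\ge1$ and every semialgebraic $R\subseteq\RR^{n+s}$ of complexity at most $\delta$, the set
$$X=\{x\in\Sigma:(x,f(x))\in R\}$$
satisfies
$$\#X^\tr(g,T)\le(\delta+g+\log T)^\kappa .$$
\end{thm}

The real coefficients that define $R$ are arbitrary and do not enter the bound. For graphs we obtain the following.

\begin{prop}\label{graph}
Let $f$ be a transcendental real-analytic function on an open interval $I$, bounded or not, satisfying a linear differential equation over $\Qbar(x)$. Then the graph of $f$ has finite order. Moreover, there is $\kappa$ such that for every nonzero $P\in\CC[x,z]$ of degree at most $\delta$, the function $P(x,f(x))$ has at most $(\delta+g+\log T)^\kappa$ zeros in $I(g,T)$.
\end{prop}

\begin{example}
The graph of $\operatorname{Ai}(-x)+\pi J_{\sqrt2}(x)+\sin(x^2)\log x$ over $]0,+\infty[$ has finite order.
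\end{example}

When $\pi$ occurs in the differential equations, the bound fails in a way that can be described. A \textbf{progression} of rank $N$ is a set
$$\{x\in S: r(x)\in\ZZ^N\},$$
where $r\colon S\to\RR^N$ is a semialgebraic map. Its complexity is that of the graph of $r$.

\begin{prop}\label{intropi}
Let $X\subseteq\Sigma$ be the zero set of a function that is holonomic over $\Qbar(\pi)$. Then $X(g,T)$ is covered by progressions of bounded rank that are contained in $X$, and whose number and complexity are bounded by a polynomial in $g$ and $\log T$.
\end{prop}

All three statements follow from Theorem~\ref{main}, which allows more general fields of coefficients. As far as we know, even the bound $O_\epsilon(T^\epsilon)$ is new in this generality. We have not computed the exponents. We also do not treat projections of $X$, for which Theorem~\ref{intro} is false (see Section~\ref{logic}).

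The proof begins by recording the number of turns made by each exponential factor of the differential system as an additional integer coordinate. This device goes back to Pila and Zannier \cite{PZ}. It was applied to oscillating special functions by Mangoubi and Weller Kadets \cite{MW} and by Binyamini, Kiro, Kozma and Pila \cite{BKKP}. The latter count tuples of Bessel zeros on an algebraic variety, which is a different problem from ours. They use o-minimality and obtain $O_\epsilon(T^\epsilon)$, or a power of $\log T$ for half-integral orders.

We then descend through algebraic varieties in the enlarged space, using neither a B\'ezout bound nor definability of the functions. On each variety the function has many rewritings with the same values at the integer points. We show that a rewriting whose terms are nearly as small as possible cannot be flat. This rests on Liouville's inequality for the minors of a matrix of derivatives, an idea found in another form in \cite{Bi19}, \cite{Bi22}. The descent stops only when some rewriting vanishes identically, and that produces a progression. Over $\Qbar$, the transcendence of $\pi$ then forces the function itself to vanish.

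\section{Counting algebraic points on holonomic sets}

We write $|\cdot|$ for the supremum norm and $\DD_r$ for the open polydisc of radius $r$ about $0$. The \textbf{size} of a nonzero integer polynomial $P$ is $t(P)=2+\deg P+\log\|P\|_1$, where $\|P\|_1$ is the sum of the absolute values of its coefficients. An algebraic point has size at most $L$ if its degree and the logarithms of the heights of its coordinates are at most $L$. All its conjugates then have norm at most $e^{L^2}$.

We use the following facts freely (see \cite{BPR}, \cite{BCR}). In a fixed number of variables, a first-order formula of bounded length applied to sets of complexity $\beta\ge2$ defines a set of complexity $\beta^{O(1)}$. Such a set is a union of $\beta^{O(1)}$ conjunctions of sign conditions, has $\beta^{O(1)}$ connected components, and has a cylindrical decomposition into $\beta^{O(1)}$ Nash cells. All these pieces have complexity $\beta^{O(1)}$.

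\begin{defn}
A field $K=\QQ(\theta)\subseteq\CC$, where $\theta$ is a finite tuple, has \textbf{finite type} if there is $\tau$ such that $|P(\theta)|\ge\exp(-t(P)^\tau)$ for every integer polynomial $P$ with $P(\theta)\ne0$.
\end{defn}

Clearing denominators shows that this does not depend on the choice of $\theta$. The field $\QQ(\pi)$ has finite type by Feldman's transcendence measure (see \cite{Wa}). By the next lemma, adjoining finitely many algebraic numbers preserves finite type.

\begin{lemm}\label{liouville}
Let $\QQ(\theta)$ have finite type. Let $P$ be an integer polynomial and $u\in\Qbar^m$ a point, both of size at most $L\ge2$. If $P(\theta,u)\neq0$, then $|P(\theta,u)|\ge\exp(-L^{O(1)})$, the constant depending only on $\theta$ and $m$.
\end{lemm}

\begin{proof}
There is a positive integer $b\le e^{mL^2}$ such that $bu$ is integral. Consider
$$\prod_\sigma\bigl(Z-b^{\deg P}P(\theta,\sigma u)\bigr),$$
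where $\sigma$ runs over the embeddings of $\QQ(u)$ in $\CC$. Its coefficients are values at $\theta$ of integer polynomials of size $L^{O(1)}$. So the nonzero ones have modulus between $\exp(-L^{O(1)})$ and $\exp(L^{O(1)})$. Cauchy's lower bound for the nonzero roots of a polynomial gives the result.
\end{proof}

We need a form of the method of Bombieri and Pila \cite{BP} for points that are merely close to a set. The argument follows Wilkie \cite{Wi}, Habegger \cite{Ha} and \cite{BNZ}. What matters for us is that the required distance does not depend on the complexity of the set. We use the refined Yomdin--Gromov lemma of Binyamini and Novikov \cite[Theorem 1]{BN19}: \emph{a semialgebraic subset of $[0,1]^d$ of dimension $e$ and complexity $\beta\ge2$ is covered by $(\beta r)^{O(1)}$ maps $\phi$ defined on $]0,1[^e$ such that $|\partial^\alpha\phi|\le\alpha!$ for all $\alpha$ of order at most $r$.}

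\begin{lemm}\label{hyper}
For each $d\ge1$ there is $a$ with the following property. Let $\beta,L\ge2$, and let $W\subseteq\RR^d$ be semialgebraic of dimension less than $d$ and complexity at most $\beta$. There are $(\beta L)^{O(1)}$ nonzero integer polynomials of size at most $L^a$ such that every algebraic point of $\RR^d$ of size at most $L$ within distance $\exp(-L^a)$ of $W$ is a zero of one of them.
\end{lemm}

\begin{proof}
Put $R=2e^{L^2}$. We may assume that $W\subseteq[-R,R]^d$. Let $s=\lceil cL^2\rceil$, with $c=c(d)$ large, and put $\eta=s^d$ and $r=s^{d+1}$.

Parametrize $W$ by $(\beta r)^{O(1)}$ maps on $]0,1[^{d-1}$ with $|\partial^\alpha\phi|\le2R\,\alpha!$ up to order $r$. Cut the cube into cubes of side $1/(4d)$, rescale each to $[-1,1]^{d-1}$, and take Taylor polynomials of degree $r-1$ at the centres. We get $(\beta r)^{O(1)}$ real polynomial maps $\varphi$, bounded by $4R$ on $\DD_4$, such that each point of $W$ is within $2R\,8^{-r}$ of some $\varphi([-1,1]^{d-1})$. Fix one of them.

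Let $Q$ have degree less than $\eta$ in each variable and integer coefficients of modulus at most $2^\eta$. Then $Q\circ\varphi$ is bounded on $\DD_4$ by $M_0=2^\eta\eta^d(4R)^{d\eta}$, so its Taylor coefficients of order $j$ are at most $M_04^{-j}$. There are at most $r^{d-1}$ coefficients of order less than $r$. The number of $Q$ with nonnegative coefficients exceeds $2^{\eta^{d+1}}=(2^r)^{r^{d-1}}$. By the box principle, some nonzero $Q$ makes all Taylor coefficients of order less than $r$ at most $2M_02^{-r}$.

If $u$ is within $2^{-r}+2R\,8^{-r}$ of $\varphi([-1,1]^{d-1})$, it follows that
$$|Q(u)|\le2^{-r}\exp(O(\eta L^2)).$$
If $u$ has size at most $L$ and $Q(u)\ne0$, the usual Liouville inequality gives
$$|Q(u)|\ge(\|Q\|_1e^{d\eta L})^{-L}\ge\exp(-O(\eta L^2)).$$
Both constants depend only on $d$. Since $r=s\eta$, the two bounds are incompatible for large $c$.
\end{proof}

\begin{defn}
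A \textbf{stratum} in $\RR^m$ of dimension $d$ and size at most $L$ is a set
$$V=\{P_1=\dots=P_{m-d}=0,\ \Delta\neq0\},$$
where the $P_i$ are integer polynomials of size at most $L$ and $\Delta$ is a minor of order $m-d$ of their Jacobian matrix. The $d$ coordinates $u=(u_1,\dots,u_d)$ whose columns do not occur in $\Delta$ are local coordinates on the analytic manifold $V$. We regard $\RR^m$ as a stratum with $\Delta=1$.
\end{defn}

\begin{lemm}\label{cut}
For each $m$ there is $a$ with the following property. Let $V\subseteq\RR^m$ be a stratum of dimension $d\ge1$ and size at most $L\ge 2$. Let $W\subseteq\RR^m$ be semialgebraic of dimension less than $d$ and complexity at most $\beta\ge2$. Then the algebraic points of $V$ of size at most $L$ within distance $\exp(-L^a)$ of $W$ are covered by $(\beta L)^{O(1)}$ strata of dimension $d-1$ and size $L^{O(1)}$.
\end{lemm}

\begin{proof}
Apply Lemma~\ref{hyper} to $u(W)$. Each point $p$ in question satisfies $Q(u(p))=0$ for one of the resulting polynomials. As $Q\ne0$, some partial derivative $Q'$ of $Q$, possibly of order zero, vanishes at $u(p)$ while some $\partial Q'/\partial u_i$ does not. Adjoin $Q'$ to the equations of $V$ and use the minor $\pm\Delta\,\partial Q'/\partial u_i$.
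\end{proof}

We now fix a field $K=\QQ(\theta)$ of finite type, with $2\pi i$ among the entries of $\theta$, and an integrable system
$$dY=\Omega Y$$
of rank $N$, where $\Omega$ is a matrix of rational $1$-forms in $x=(x_1,\dots,x_n)$ over $K$. Choose a nonzero $D\in\ZZ[\theta][x]$ such that $D\Omega$ has coefficients in $\ZZ[\theta][x]$, and put $U=\{x\in\CC^n:D(x)\ne0\}$. Implied constants may depend on these data.

The behaviour of solutions at the boundary of $U$ is described by the following theorem. Its formal part is due to Mochizuki \cite{Mo} and Kedlaya \cite{Ke}, and the sectorial part is in \cite{Mo}. For convenient statements see \cite[Theorem 1.10]{Mo26} and \cite[Theorems 3.1 and 3.2]{Hi}. When $n=1$ it is the classical theorem of Hukuhara and Turrittin.

\begin{thm}[Kedlaya, Mochizuki]\label{KM}
There is a smooth projective compactification $\overline U$ of $U$, with normal crossing boundary, having the following property. Let $z_1,\dots,z_n$ be local coordinates centred at a point of $\overline U$, in which the boundary is $z_1\cdots z_b=0$, and let $\vartheta\in\RR^b$. For small $\epsilon$, on the multisector
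$$0<|z_i|<\epsilon,\ \ |\arg z_i-\vartheta_i|<\epsilon\ \ (i\le b),\qquad |z_i|<\epsilon\ \ (i>b),$$
the system has a fundamental matrix $A_0\diag(e^{\chi_1},\dots,e^{\chi_N})$, where $A_0$, $A_0^{-1}$ and $\chi=(\chi_1,\dots,\chi_N)$ are holomorphic and bounded by a constant times a power of $|z_1\cdots z_b|^{-1}$.
\end{thm}

In the usual formulation, the system splits on the multisector into logarithmic connections twisted by the $e^{\chi_j}$. Flat frames of a logarithmic connection and their inverses have moderate growth, and we have absorbed them into $A_0$.

\begin{lemm}\label{charts}
For $\lambda\ge2$ there are $O(\lambda^n)$ injective holomorphic maps $\varpi\colon\DD_4\to U$, semialgebraic of complexity $O(1)$, such that:
\begin{enumerate}
\item the sets $\varpi(\DD_1)$ cover $\{x\in\CC^n:|x|\le e^\lambda,\ |D(x)|\ge e^{-\lambda}\}$;
\item on $\varpi(\DD_4)$ there is a fundamental matrix $A_0\diag(e^{\chi_j})$ with $A_0$, $A_0^{-1}$ and $\chi$ holomorphic and bounded by $e^{O(\lambda)}$;
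\item $\varpi(\DD_2)$ contains the $e^{-O(\lambda)}$-neighbourhood of $\varpi(\DD_1)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Take algebraic functions as the coordinates in Theorem~\ref{KM}, and allow $b=0$ at points of $U$. By compactness of $\overline U$ and of the tori of directions, finitely many multisectors cover $U$, even after $\epsilon$ is halved.

The function $|D(x)|/(1+|x|)^{1+\deg D}$ extends continuously by zero to the boundary. By \L ojasiewicz's inequality, the points in (1) therefore satisfy $|z_i|\ge e^{-O(\lambda)}$ for $i\le b$. Cover this part of each halved multisector by $O(\lambda^b)$ polydiscs. For $i\le b$ take the $i$th radius to be a small fixed multiple of $|z_i|$ at the centre, and for $i>b$ take it small and fixed. Rescaling these polydiscs to $\DD_1$ gives maps with properties (1) and (2).

The matrix $\partial z/\partial x$ is meromorphic with poles on the boundary. Hence $(d\varpi)^{-1}$ is bounded by $e^{O(\lambda)}$, which gives (3).
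\end{proof}

\begin{notation}\label{setup}
Fix $\delta,g,T\ge1$, with $\delta$ an integer, and put
$$\ell=\delta+g+\log T.$$
By Lemma~\ref{liouville}, we can apply Lemma~\ref{charts} with $\lambda=\ell^{O(1)}$ so that the sets $\varpi(\DD_1)$ cover $(U\cap\RR^n)(g,T)$. Fix one of these maps $\varpi$.

The monomials of degree $\delta$ in the components of $Y$ satisfy the $\delta$th symmetric power of the system. This has the fundamental matrix
$$\Psi=\operatorname{Sym}^\delta(A_0)\,\diag(e^{\alpha\cdot\chi}),$$
where $\alpha$ runs over the elements of $\NN^N$ with sum $\delta$. List the entries of $\Psi$, row by row, as
$$\phi_j=a_je^{q_j},\qquad q_j=\alpha_j\cdot\chi\qquad(1\le j\le M),$$
so that $M=\ell^{O(1)}$. Let $E$ be their linear span over $\CC$. It contains $P(Y)$ for every form $P$ of degree $\delta$ and every solution $Y$ on $\varpi(\DD_4)$.

Take the direct sum of one copy of the symmetric power for each row of $\Psi$. This is a system of rank $M$ whose matrix $\Omega'$ has as entries integer combinations of those of $\Omega$, with coefficients at most $\delta$. It has a fundamental matrix $A\diag(e^{q_j})$ with $A$ and $A^{-1}$ bounded by $\exp(\ell^{O(1)})$. For a suitable row vector $\mathbf e$ of zeros and ones,
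$$\mathbf e\,A\diag(e^{q_j})=(\phi_1,\dots,\phi_M).$$

Fix $F=\sum_jc_j\phi_j\in E$. No constant below depends on $c\in\CC^M$. Introduce new coordinates $y\in\RR^N$, and put $m=n+N$ and $k_j=\alpha_j\cdot y$. Let $\mathcal Z$ be the set of points $(x,y)\in\RR^m$ such that
$$x\in(\varpi(\DD_1)\cap\RR^n)(g,T),\qquad F(x)=0,\qquad y_i=\lfloor\Im\chi_i(x)/2\pi\rfloor\ \ (i\le N).$$
These points have size $\ell^{O(1)}$, and at each of them
\begin{equation}\label{phase}
k_j\in\ZZ,\qquad 0\le\Im q_j-2\pi k_j\le2\pi\delta .
\end{equation}

A \textbf{piece} of a stratum $V\subseteq\RR^m$ is a connected component of $V\cap(\varpi(\DD_2)\times\RR^N)$. A piece $B$ is \textbf{resonant} if there are $F_1,\dots,F_M\in E$ such that
\begin{equation}\label{res}
F=\sum_lF_l,\qquad\text{and}\qquad\sum_le^{-2\pi ik_l}F_l(x)=0\ \text{ identically on }B.
\end{equation}
\end{notation}

The following proposition is the main step.

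\begin{prop}\label{descent}
Let $B$ be a piece of a stratum $V$ of dimension $d\ge1$ and size $\ell^{O(1)}$. If $B$ is not resonant, then $\mathcal Z\cap B$ is covered by $\ell^{O(1)}$ strata of dimension $d-1$ and size $\ell^{O(1)}$.
\end{prop}

\begin{proof}
Let $L=\ell^{O(1)}$ bound the sizes of $V$ and of the points of $\mathcal Z$, and let $a$ be given by Lemma~\ref{cut}. It suffices to find $\ell^{O(1)}$ semialgebraic sets of dimension less than $d$ and complexity $\ell^{O(1)}$ such that each point of $\mathcal Z\cap B$ is within $\exp(-L^a)$ of one of them.

\smallskip\noindent\emph{Step 1: the matrix of derivatives.}
For a complex $M\times M$ matrix $C=(c_{jl})$, put
$$G_C=\sum_{j,l}c_{jl}\phi_je^{-2\pi ik_l},\qquad Z_C=A\diag(e^{q_j})\,C\diag(e^{-2\pi ik_l}).$$
Then $G_C$ is the sum of the entries of $\mathbf eZ_C$, and
$$dZ_C=\Omega'Z_C-2\pi i\,Z_C\diag(dk_l).$$
Put $\nu=M^2$ and differentiate along $V$ with respect to the local coordinates $u$. The vector of derivatives of $G_C$ of order at most $\nu$ at $p\in B$ is then $\mathcal M(p)Z_C(p)$, where $Z_C(p)$ is read as a vector in $\CC^\nu$ and the matrix $\mathcal M$ does not depend on $C$.

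The vector fields $\Delta\,\partial/\partial u_i$ have integer polynomial coefficients of size $\ell^{O(1)}$. By induction on the order of differentiation, the entries of $(\Delta D)^{2\nu}\mathcal M$ are integer polynomials in $(\theta,x,y)$ of size $\ell^{O(1)}$. The same then holds for its minors.

Let $\mathcal R=\{C:G_C=0\text{ on }B\}$ and $s=\nu-\dim\mathcal R$. The map $C\mapsto Z_C(p)$ is bijective and sends $\mathcal R$ into $\ker\mathcal M(p)$. Hence $\mathcal M(p)$ has rank at most $s$, and
\begin{equation}\label{kernel}
\ker\mathcal M(p)=\{Z_C(p):C\in\mathcal R\}\quad\text{whenever the rank is }s.
\end{equation}
The functions $G_C|_B$ form an $s$-dimensional space of analytic functions on a connected manifold. By the generalized Wronskian criterion, their derivatives of order less than $s$ have rank $s$ somewhere. So the set $W_0\subseteq B$ where $\mathcal M$ has smaller rank has dimension less than $d$. It has complexity $\ell^{O(1)}$, since it is cut out by a sum of squared moduli of minors. We take $W_0$ as one of our sets.

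From now on let $p\in\mathcal Z\cap B\setminus W_0$. By Lemma~\ref{liouville}, the numbers $\Delta(p)$, $D(p)$ and some minor of $\mathcal M(p)$ of order $s$ have modulus at least $\exp(-\ell^{O(1)})$. The entries of $\mathcal M(p)$ are at most $\exp(\ell^{O(1)})$. The product of the nonzero singular values dominates that minor, so each of them is at least $\exp(-\ell^{O(1)})$. Thus
\begin{equation}\label{singular}
|\mathcal M(p)Z|\ge\exp(-\ell^{O(1)})\operatorname{dist}(Z,\ker\mathcal M(p))\qquad(Z\in\CC^\nu).
\end{equation}

\smallskip\noindent\emph{Step 2: rewriting $F$ with small terms.}
Let $\sigma(C)\in\CC^M$ be the vector of row sums of $C$, and put $\mathcal R'=\sigma(\mathcal R)$. Where $y$ is integral, $G_C=\sum_j\sigma(C)_j\phi_j$. Therefore $\sum_jc'_j\phi_j$ vanishes on $\mathcal Z\cap B$ for every $c'\in c+\mathcal R'$. Also $c\notin\mathcal R'$, since otherwise the columns of a matrix $C\in\mathcal R$ with $\sigma(C)=c$ would give \eqref{res}.

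Let $e_1,\dots,e_M$ be the images of the standard basis in $\CC^M/\mathcal R'$, and put $w_j=|e^{q_j(p)}|$. Among the sets $J$ for which $(e_j)_{j\in J}$ is a basis, choose one that maximizes
$$|\det(e_j)_{j\in J}|\prod_{j\in J}w_j^{-1}.$$
The product depends on $J$ only through $\sum_{j\in J}\alpha_j\in\ZZ^N$, which takes $\ell^{O(1)}$ values. For each value, keep one $J$ with largest determinant. In this way only $\ell^{O(1)}$ sets $J$ are used as $p$ varies.

Let $c^J\neq0$ be the unique element of $c+\mathcal R'$ supported on $J$, and put
$$\mu=\max_j|c^J_j|w_j,\qquad G=G_{\diag(c^J)}=\sum_jc^J_ja_je^{q_j-2\pi ik_j}.$$
Then $G(p)=0$. By Cramer's rule and the choice of $J$, each $e_l/w_l$ is a combination of the $e_j/w_j$, $j\in J$, with coefficients of modulus at most $1$. Hence
$$\mu\le\sum_l|c'_l|w_l\qquad\text{for all }c'\in c+\mathcal R'.$$
Apply this to $c'=\sigma(C)$, where $C\in\diag(c^J)+\mathcal R$. We get
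$$\mu\le\sum_{j,l}|c_{jl}|w_j=\sum_{j,l}\bigl|(A^{-1}Z_C)_{jl}(p)\bigr|\le\exp(\ell^{O(1)})\,|Z_C(p)|.$$
By \eqref{kernel} and \eqref{singular}, some derivative of $G$ of order at most $\nu$ at $p$ has modulus at least $\exp(-\ell^{O(1)})\mu$.

\smallskip\noindent\emph{Step 3: $G$ is not flat near $p$.}
Let $\gamma$ parametrize $V$ near $p$, with $\gamma(0)=p$ and $u(\gamma(v))=u(p)+v$. Use the implicit function theorem with the lower bound on $\Delta(p)$, then Lemma~\ref{charts}(3) and Cauchy's inequalities. They give $\lambda=\ell^{O(1)}$, independent of $p$, such that on the complex polydisc $|v|\le e^{-\lambda}$:
\begin{itemize}
\item $\gamma$ is holomorphic, lies over $\varpi(\DD_2)$, and sends real points into $B$;
\item $|\gamma(v)-p|\le e^\lambda|v|$;
\item each $q_j-2\pi ik_j$ differs from its value at $p$ by at most $1/2$.
\end{itemize}
Increasing $\lambda$, we may also assume that $3^{d\nu}$ and $2M(1+\sup|a_j|)$ are at most $e^\lambda$. Then $|G\circ\gamma|\le e^\lambda\mu$. By Step 2 we may assume that some Taylor coefficient of $G\circ\gamma$ of order at most $\nu$ has modulus at least $e^{-\lambda}\mu$.

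By V.~Markov's inequality, the coefficients of a polynomial of degree at most $\nu$ in $d$ variables are at most $3^{d\nu}$ times its maximum modulus on $[-1,1]^d$. Apply this to the Taylor polynomial of $G\circ\gamma$, and bound the remainder by Cauchy's inequalities. For $0<\rho\le\frac13e^{-(\nu+4)\lambda}$ we find a real $v$ with $|v|\le\rho$ and
\begin{equation}\label{notflat}
|G(\gamma(v))|\ge\bigl(e^{-2\lambda}\rho^\nu-2e^\lambda(\rho e^\lambda)^{\nu+1}\bigr)\mu\ge\rho^{\nu+1}\mu .
\end{equation}

\smallskip\noindent\emph{Step 4: a semialgebraic model of $G$.}
Choose $\Lambda=\ell^{O(1)}$ large compared with $\lambda$ and $\delta$, and so large that $\rho=\exp(-\Lambda/(4\nu+4))$ is admissible in \eqref{notflat} and satisfies $e^\lambda\rho\le\exp(-L^a)$. This is possible because $L$, $a$, $\nu$ and $\lambda$ have already been fixed.

Let $h$ be an index with $|c^J_h|w_h=\mu$. For each $j$ with $c_j^J\ne0$, put
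$$\psi_j=\log(c^J_j/c^J_h)+q_j-q_h-2\pi i(k_j-k_h),$$
using the principal logarithm. At $p$ we have $\Re\psi_j\le0$, and $|\Im\psi_j|\le\pi+2\pi\delta$ by \eqref{phase}. Along $\gamma$, each $\psi_j$ differs from its value at $p$ by at most $1$. The function
$$\widehat G=\frac{G}{c^J_he^{q_h-2\pi ik_h}}=\sum_ja_je^{\psi_j}$$
vanishes at $p$. By \eqref{notflat}, it has modulus at least $\frac12e^{-\Lambda/4}$ at $\gamma(v)$.

Let $I$ be the set of $j$ with $c_j^J\neq0$ and $\Re\psi_j(p)\ge-\Lambda$. For given $J$ and $h$, this set is determined by the signs of at most $M$ affine functions at the point $\Re\chi(p)\in\RR^N$. So only $\ell^{O(1)}$ triples $(J,h,I)$ occur.

Form $\widetilde G$ from $\sum_{j\in I}a_je^{\psi_j}$ by two replacements. Replace each $a_j$ and $q_j$ by a Taylor polynomial in $\varpi^{-1}(x)$ that is accurate to $e^{-\Lambda}$ on $\DD_2$. Replace the exponential by a Taylor polynomial that is accurate to $e^{-\Lambda}$ on the disc of radius $3\Lambda$. Degree $O(\Lambda)$ suffices in both cases. Thus $\widetilde G$ is a semialgebraic function on $B$, of complexity $\ell^{O(1)}$, that depends only on $(J,h,I)$.

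Along $\gamma$, the omitted terms are $O(|a_j|e^{-\Lambda})$, and the others have $|\psi_j|\le2\Lambda$ and $\Re\psi_j\le1$. Hence $|\widehat G-\widetilde G|=O(e^{\lambda-\Lambda})$ there, and so
$$|\widetilde G(p)|<e^{-\Lambda/2}<|\widetilde G(\gamma(v))|.$$
Let $W_{J,h,I}$ be the boundary in $B$ of $\{|\widetilde G|\le e^{-\Lambda/2}\}$. It has dimension less than $d$ and complexity $\ell^{O(1)}$. It meets the path $\gamma([0,v])$, so it passes within $e^\lambda\rho\le\exp(-L^a)$ of $p$. These sets and $W_0$ are the required ones.
\end{proof}

It remains to describe the resonant pieces.

\begin{lemm}\label{resonant}
Let $B$ be a resonant piece of a stratum of size $\ell^{O(1)}$, and suppose that $B$ meets $\mathcal Z$.
\begin{enumerate}
\item The projection of $\mathcal Z\cap B$ to $\RR^n$ is covered by $\ell^{O(1)}$ progressions, of bounded rank and of complexity $\ell^{O(1)}$, on which $F$ vanishes.
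\item If $\Omega$ is defined over a subfield $K_0$ over which $\pi$ is transcendental, then $F$ vanishes on the whole projection of $B$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Decompose $B$ into cylindrical Nash cells, with the coordinates $x$ first. Let $\Gamma$ be a cell and $x$ a point of its projection. The fibre $\Gamma_x\subseteq\RR^N$ is a connected Nash manifold. Write $l\sim l'$ if $k_l-k_{l'}$ is constant on $\Gamma_x$.

There is a Nash arc in $\Gamma_x$ on which the nonconstant differences remain nonconstant, unless $\Gamma_x$ is a point. Exponentials of algebraic functions with nonconstant differences are linearly independent. So \eqref{res} splits into one relation $\sum_le^{-2\pi ik_l}F_l(x)=0$ for each class. It follows that
\begin{equation}\label{integrality}
F(x)=0\quad\text{if }k_l-k_{l'}\in\ZZ\text{ on }\Gamma_x\text{ whenever }l\sim l'.
\end{equation}
This condition holds if $\Gamma_x$ contains an integer point.

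The vectors $\alpha_l-\alpha_{l'}$ with $l\sim l'$ span a subspace of $\QQ^N$. This subspace determines $\sim$, and it is spanned by at most $N$ such vectors. So only $\ell^{O(1)}$ relations $\sim$ occur, each on a semialgebraic set $S$ of points $x$ of complexity $\ell^{O(1)}$. Choose a basis $(b_i)$ of the subgroup of $\ZZ^N$ generated by these vectors, and for $x\in S$ let $r_i(x)$ be the constant value of $b_i\cdot y$ on $\Gamma_x$. The condition in \eqref{integrality} says that all $r_i(x)$ are integers. It therefore defines a progression of rank at most $N$.

(2) Let $p\in\mathcal Z\cap B$, and parametrize $B$ near $p$ by $\gamma(v)$ as above. The Taylor coefficients of $\gamma$ are algebraic. The space $E$ is spanned by the entries of any fundamental matrix of the symmetric power, and we take the one equal to the identity at $p$. Hence the germs of $E$ along $\gamma$ have a basis $(f_j)$ with Taylor coefficients in the algebraic closure $\overline{K_0}$. Let $\xi_1,\dots,\xi_b$ be the distinct germs among the $k_l\circ\gamma-k_l(p)$.

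We claim that the germs $e^{-2\pi i\xi_h}f_j$ are linearly independent over $\CC$. The Taylor coefficients of the germs $e^{\tau\xi_h}f_j$ form a matrix over $\overline{K_0}[\tau]$, with one column for each pair $(h,j)$. If the claim fails, its maximal minors vanish at $\tau=-2\pi i$. By transcendence they vanish identically. So there are polynomials $P_{hj}(\tau)$, not all zero, such that
$$\sum_{h,j}P_{hj}(\tau)\,e^{\tau\xi_h(v)}f_j(v)=0$$
for all $\tau\in\CC$ and all small $v$. For a dense set of $v$ the numbers $\xi_h(v)$ are distinct, so the functions $\tau\mapsto e^{\tau\xi_h(v)}$ are linearly independent over $\CC[\tau]$. Thus $\sum_jP_{hj}(\tau)f_j=0$ for each $h$, a contradiction.

Since the $k_l(p)$ are integers, \eqref{res} reads $\sum_he^{-2\pi i\xi_h}F^{(h)}=0$, where the germs $F^{(h)}$ lie in the span of the $f_j$ and add up to $F\circ\gamma$. By the claim they all vanish. So $F$ vanishes on $B$ near $p$, and hence on all of $B$.
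\end{proof}

\begin{thm}\label{main}
Let $K$ be a field of finite type containing $\pi$. Let $\Sigma\subseteq\RR^n$ be semialgebraic, and let $f\colon\Sigma\to\CC^s$ have components that are holonomic over $K$. There is $\kappa$ with the following property. Let $\delta,g,T\ge1$ and $\ell=\delta+g+\log T$. Let $P$ be a complex polynomial of degree at most $\delta$, and put
$$X=\{x\in\Sigma:P(x,f(x))=0\}.$$
\begin{enumerate}
\item The set $X(g,T)$ is covered by at most $\ell^\kappa$ progressions contained in $X$, each of rank at most $\kappa$ and complexity at most $\ell^\kappa$.
\item Suppose that $f$ is holonomic over a subfield $K_0\subseteq K$ over which $\pi$ is transcendental. Then there is a semialgebraic set $S$ of complexity at most $\ell^\kappa$ such that $X(g,T)\subseteq S\subseteq X$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $i\in K$ and that $\delta$ is an integer. In case (1) put $K_0=K$. We argue by induction on $n$, the case $n=0$ being trivial.

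The partial derivatives of a nonzero holonomic function span a finite-dimensional space over $K_0(x)$. A basis consisting of the function and some of its derivatives satisfies an integrable system over $K_0$. Take the direct sum of these systems for the nonzero functions among $1,x_1,\dots,x_n,f_1,\dots,f_s$. We obtain a system $dY=\Omega Y$ over $K_0$, and a solution $Y$ near $\Sigma\cap U$, such that $P(x,f(x))$ is a form of degree $\delta$ in $Y$. The system does not depend on $P$.

First consider the points of $X(g,T)$ in $U$. There are $\ell^{O(1)}$ maps $\varpi$ in Notation~\ref{setup}, and each $\Sigma\cap\varpi(\DD_2)$ has $O(1)$ connected components. On such a component $\Sigma_0$, the vector $Y$ agrees with a single solution on $\varpi(\DD_4)$, so $P(x,f(x))$ agrees with a single $F\in E$.

Start with the stratum $\RR^m$ and apply Proposition~\ref{descent} repeatedly. A stratum of size $\ell^{O(1)}$ has $\ell^{O(1)}$ pieces, and there are at most $m=n+N$ rounds. A piece of dimension zero that meets $\mathcal Z$ is resonant: take $F_1=F$ and the other $F_l$ zero. Hence $\mathcal Z$ is covered by $\ell^{O(1)}$ resonant pieces of strata of size $\ell^{O(1)}$. Apply Lemma~\ref{resonant} and intersect the resulting sets with $\Sigma_0$. This deals with the points in $U$.

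Now consider the algebraic points where $D$ vanishes. They lie on a fixed hypersurface over $\QQ$, as one sees by expanding the coefficients of $D$ in a basis over $\Qbar$ and taking a norm. The real points of this hypersurface form finitely many Nash cells defined over $\Qbar\cap\RR$. After a permutation of coordinates, each cell is the graph of an analytic map $\Phi(x')$, algebraic over $\QQ(x')$, on an open subset of $\RR^{n'}$ with $n'<n$.

The components of $\Phi$ and of $f(x',\Phi(x'))$ are holonomic over $K_0$. Indeed, the module generated by $f_j$ over the Weyl algebra embeds in the direct image of an integrable connection. Direct and inverse images preserve holonomicity \cite[Theorem 3.2.3]{HTT}. So the inverse image of this module on the smooth part of the Zariski closure of the cell has finite generic rank.

Apply the induction hypothesis to the map $x'\mapsto(\Phi(x'),f(x',\Phi(x')))$ on $\{x':(x',\Phi(x'))\in\Sigma\}$, with the same $P$, and lift the resulting sets to the cell.
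\end{proof}

\section{Some examples}

We first derive the general statements of the introduction. If $K_0$ is a number field, then $K_0(\pi)$ has finite type and $\pi$ is transcendental over $K_0$. Finitely many differential operators involve only finitely many algebraic numbers, so Proposition~\ref{intropi} is a case of Theorem~\ref{main}(1).

\begin{proof}[Proof of Theorem~\ref{intro}]
The set $R$ is a union of $\ell^{O(1)}$ sets
$$\{P=0,\ Q_1>0,\dots,Q_e>0\},$$
where $P$ is a sum of squares of degree at most $2\delta$. For each of them, let $S$ be the set given by Theorem~\ref{main}(2).

Let $x\in X^\tr(g,T)$, and choose one of these sets containing $(x,f(x))$. Then $x\in S$. If $x$ were not isolated in $S$, there would be a semialgebraic arc in $S$ starting at $x$. The strict inequalities persist near $x$, so an initial part of this arc would lie in $X$, which is impossible. Finally, $S$ has only $\ell^{O(1)}$ isolated points.
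\end{proof}

\subsection{The case of graphs}

\begin{proof}[Proof of Proposition~\ref{graph}]
The graph is the zero set of the holonomic function $z-f(x)$ on $I\times\RR$, and it contains no semialgebraic arc. So Theorem~\ref{intro} applies. For the second statement, $P(x,f(x))$ is a nonzero analytic function. The set $S$ of Theorem~\ref{main}(2) is therefore finite, and it has $\ell^{O(1)}$ points.
\end{proof}

The second statement is an arithmetic substitute for the B\'ezout bound of \cite{CM}. An algebraic curve may meet the graph over $[-T,T]$ in a number of points that grows like a power of $T$. Only polylogarithmically many of them have a rational abscissa of height at most $T$.

Complex arguments are covered too. If $f(z)$ is holomorphic and holonomic over $\Qbar$, then $f(x+iy)$ is holonomic in $(x,y)$. If $z$ has degree at most $g$ and height at most $T$, then $(x,y)$ has degree at most $2g^2$ and height at most $4T^2$. Thus Proposition~\ref{graph} holds for any transcendental branch of a solution on a semialgebraic domain in $\CC$, such as a slit plane.

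\subsection{Spirals}

The main examples of \cite{CM} can be recovered for all real values of their parameters, since those parameters can be placed in $R$. Consider the spiral $\mathbb S_\omega=\{e^{(1+i\omega)t}:t\in\RR\}\subseteq\RR^2$, with $\omega\ne0$. Cover the punctured plane by two slit planes. On each, $\arg z$ and $\log|z|$ are holonomic over $\QQ$, because their derivatives are rational. Each point of $\mathbb S_\omega(g,T)$ lies on one of $O((1+|\omega|)(1+g\log T))$ transcendental arcs
$$\arg z+2\pi j=\omega\log|z|\qquad(j\in\ZZ).$$
Theorem~\ref{intro} is uniform in $j$ and $\omega$, so
$$\#\mathbb S_\omega(g,T)\le(1+|\omega|)(1+g+\log T)^\kappa$$
with $\kappa$ absolute. The graph of $\sin(c\log^ex)$, for real $c\neq0$ and an integer $e\ge1$, is treated in the same way using $\arcsin$ and $\log$.

\subsection{Oscillatory integrals}

Let $\Gamma\subseteq\RR^n$ be a bounded semialgebraic set defined over $\Qbar\cap\RR$. The function
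$$f(\xi)=\int_\Gamma e^{-i\xi\cdot t}\,dt$$
is entire and holonomic over $\Qbar$ (see Oaku \cite{Oa}). By Theorem~\ref{intro}, the transcendental part of each of its level sets in $\RR^n$ has finite order, uniformly in the level.

The Fourier transform in the other usual normalization, $f(2\pi\xi)$, is holonomic over $\Qbar(\pi)$. By Proposition~\ref{intropi}, its zeros in $\ZZ^n\cap[-T,T]^n$ lie in $(\log T)^{O(1)}$ progressions on which it vanishes. For the unit cube, the zero set is the union of the progressions $\{\xi:\xi_i\in\ZZ\setminus\{0\}\}$.

\section{Some connections to logic}\label{logic}

Comte and Miller \cite[\S4]{CM} ask how far o-minimality is needed for counting theorems. They observe that a structure defining $\ZZ$ cannot satisfy one for all its definable sets. The sets of Theorem~\ref{intro} often do define $\ZZ$ over the real field. For instance, $\pi\ZZ$ is the set of limits of differences of large zeros of $J_0$. What Theorem~\ref{intro} shows is that Wilkie's bound nevertheless survives in such structures for quantifier-free formulas in which the functions are not nested. None of these restrictions can be dropped.

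\begin{prop}
Theorem~\ref{intro} becomes false if one allows a single existential quantifier, a single composition of holonomic functions, or the coefficient $\pi$ in the differential equations. Its bound cannot be replaced by one independent of $T$.
\end{prop}

\begin{proof}
The functions $\sin u$ and $\sin(ux)$ are holonomic over $\QQ$, and
$$\ZZ=\{x:\exists u\in\,]3,4[\,,\ \sin u=\sin(ux)=0\}.$$
The function $\sin\pi x$ is holonomic over $\QQ(\pi)$. It is also the composite of $\sin x$ and $\pi x$, both holonomic over $\QQ$. Finally, the transcendental curve $\log z=x\log2$ is covered by Theorem~\ref{intro} and contains the points $(j,2^j)$ for $j\in\ZZ$.
\end{proof}

Two questions are left open here. Does Theorem~\ref{main} hold for every finitely generated field containing $\pi$? Finite type was used only through Lemma~\ref{liouville}. And does Theorem~\ref{main}(1) extend to projections along bounded fibres? The formula above for $\ZZ$ shows that progressions would then be needed even over $\QQ$.

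\begin{thebibliography}{99}

\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{Bi19} G. Binyamini, Zero counting and invariant sets of differential equations, \emph{Int. Math. Res. Not.} (2019).

\bibitem{Bi22} G. Binyamini, Point counting for foliations over number fields, \emph{Forum Math. Pi} 10 (2022).

\bibitem{BKKP} G. Binyamini, A. Kiro, G. Kozma and J. Pila, Counting Bessel zeros and applications, arXiv:2610.28477.

\bibitem{BN17} G. Binyamini and D. Novikov, Wilkie's conjecture for restricted elementary functions, \emph{Ann. of Math.} 186 (2017).

\bibitem{BN19} G. Binyamini and D. Novikov, Complex cellular structures, \emph{Ann. of Math.} 190 (2019).

\bibitem{BNZ} G. Binyamini, D. Novikov and B. Zak, Wilkie's conjecture for Pfaffian structures, \emph{Ann. of Math.} 199 (2024).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

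\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989).

\bibitem{CM} G. Comte and C. Miller, Points of bounded height on oscillatory sets, arXiv:1601.03033.

\bibitem{CY} G. Comte and Y. Yomdin, Zeroes and rational points of analytic functions, arXiv:1608.02455.

\bibitem{Ha} P. Habegger, Diophantine approximations on definable sets, \emph{Selecta Math.} 24 (2018).

\bibitem{Hi} M. Hien, Periods for flat algebraic connections, \emph{Invent. Math.} 178 (2009); numbering as in arXiv:0803.3463.

\bibitem{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

\bibitem{Ke} K. S. Kedlaya, Good formal structures for flat meromorphic connections, II: Excellent schemes, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem{MW} D. Mangoubi and A. Weller Kadets, On common roots of Legendre polynomials, preprint, 2024.

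\bibitem{Mo} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).

\bibitem{Mo26} T. Mochizuki, Algebraic integrable connections with bounded irregularity, arXiv:2603.02750.

\bibitem{Oa} T. Oaku, Algorithms for integrals of holonomic functions over domains defined by polynomial inequalities, \emph{J. Symbolic Comput.} 50 (2013).

\bibitem{PW} J. Pila and A. J. Wilkie, The rational points of a definable set, \emph{Duke Math. J.} 133 (2006).

\bibitem{PZ} J. Pila and U. Zannier, Rational points in periodic analytic sets and the Manin--Mumford conjecture, \emph{Rend. Lincei Mat. Appl.} 19 (2008).

\bibitem{Sh} A. B. Shidlovskii, \emph{Transcendental numbers}, de Gruyter, 1989.

\bibitem{Su} A. Surroca, Valeurs alg\'ebriques de fonctions transcendantes, \emph{Int. Math. Res. Not.} (2006).

\bibitem{Wa} M. Waldschmidt, Transcendence measures for exponentials and logarithms, \emph{J. Austral. Math. Soc. Ser. A} 25 (1978).

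\bibitem{Wi} A. J. Wilkie, Rational points on definable sets, in \emph{O-minimality and Diophantine geometry}, Cambridge Univ. Press, 2015.

\end{thebibliography}

\end{document}
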